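\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Not}[Thm]{Notation}
\numberwithin{equation}{section}

\title{Smooth Liv\v{s}ic regularity for accessible\\ and center bunched diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
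We prove that every continuous solution of the cohomological equation with $C^\infty$ data over an accessible, center bunched partially hyperbolic diffeomorphism is $C^\infty$. The center may have any dimension, and neither dynamical coherence, local accessibility nor an invariant volume is assumed. Wilkinson's regularity theorem gives this conclusion only under infinitely many bunching conditions, which force all center Lyapunov exponents to vanish. As a consequence, the periodic cycle functionals are the only obstructions to solving the equation, up to a constant, in the smooth category.
\end{abstract}

\maketitle

\section{Introduction}

The regularity of the solutions $\Phi$ of the cohomological equation
\begin{equation}\label{CE}
\Phi\circ f-\Phi=\varphi
\end{equation}
is a basic issue in smooth rigidity theory. For Anosov diffeomorphisms $f$ it is well understood, see \cite{Livsic}, \cite{LMM} and \cite{Journe}. Partially hyperbolic systems have been studied in \cite{Veech}, \cite{KK}, \cite{dlL}, \cite{Dolgopyat} and \cite{Wilkinson}, and related recent work includes \cite{LiShi}, \cite{LP} and \cite{LXZ}. The central question in the smooth category is the following.
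\begin{quote}
Let $f$ be a smooth, accessible, partially hyperbolic diffeomorphism and let $\varphi$ be smooth. Is every continuous solution of \eqref{CE} smooth?
\end{quote}
We give a positive answer for all center bunched diffeomorphisms, the class considered in the ergodicity theorem of Burns and Wilkinson \cite{BW}.

To state the result we fix some terminology. Throughout, $M$ is a closed connected manifold, and smooth means $C^\infty$. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, a Riemannian metric and continuous positive functions $\nu<\gamma<\hat\gamma^{-1}<\hat\nu^{-1}$ with $\nu,\hat\nu<1$, such that
\begin{equation}\label{PH}
\|Df\,v^s\|<\nu,\qquad \gamma<\|Df\,v^c\|<\hat\gamma^{-1},\qquad \hat\nu^{-1}<\|Df\,v^u\|
\end{equation}
at every point, for all unit vectors $v^\ast\in E^\ast$. It is \emph{center bunched} if these functions can be chosen with
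\begin{equation}\label{CB}
\max\{\nu,\hat\nu\}<\gamma\hat\gamma .
\end{equation}
The bundles $E^s$ and $E^u$ are tangent to foliations $\W^s$ and $\W^u$. The diffeomorphism is \emph{accessible} if any two points can be joined by finitely many arcs, each contained in a leaf of $\W^s$ or $\W^u$.

\begin{Thm}\label{Main}
Let $f$ be a smooth partially hyperbolic diffeomorphism of $M$ which is accessible and center bunched, and let $\varphi\in C^\infty(M)$. Then every continuous solution $\Phi$ of \eqref{CE} is smooth.
\end{Thm}

\subsection{Preliminaries}
Katok and Kononenko \cite{KK} proved the smoothness of $\Phi$ under a local accessibility condition when the bundles $E^s$ and $E^u$ are smooth. De la Llave \cite{dlL} extended their work, again under strong regularity assumptions on the bundles, which in general are only H\"older continuous. Dolgopyat \cite{Dolgopyat} treated compact group extensions of Anosov diffeomorphisms. He also gave an essentially accessible example with a smooth $\varphi$ and a continuous solution which is not $C^1$. Thus essential accessibility would not suffice in Theorem \ref{Main}.

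The closest earlier result is due to Wilkinson. It involves the \emph{periodic cycle functionals} of \cite{KK}. To a closed chain of stable and unstable arcs one associates the sum, over its arcs $[x,y]$, of
\begin{equation*}
\sum_{j\geq0}\bigl(\varphi(f^jx)-\varphi(f^jy)\bigr)\quad\text{if }y\in\W^s(x),\qquad
\sum_{j\geq1}\bigl(\varphi(f^{-j}y)-\varphi(f^{-j}x)\bigr)\quad\text{if }y\in\W^u(x).
\end{equation*}
One calls $f$ \emph{strongly $r$-bunched} if the functions in \eqref{PH} can be chosen with
\begin{equation*}
\max\{\nu,\hat\nu\}<\min\{\gamma^r,\hat\gamma^r\},\qquad \nu<\gamma\hat\gamma^r,\qquad \hat\nu<\hat\gamma\gamma^r .
\end{equation*}
For smooth data her theorem contains the following statements.

\begin{Thm}[{\cite[Theorem A]{Wilkinson}}]\label{WThm}
Let $f$ be smooth, partially hyperbolic and accessible, and let $\varphi\in C^\infty(M)$.
\begin{enumerate}
\item There are a continuous $\Phi$ and a constant $c$ with $\varphi=\Phi\circ f-\Phi+c$ if and only if all periodic cycle functionals vanish on $\varphi$.
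\item If $f$ is center bunched and preserves a smooth volume, then every measurable solution of \eqref{CE} agrees almost everywhere with a continuous solution.
\item If $f$ is strongly $r$-bunched, then every continuous solution of \eqref{CE} is $C^r$.
\end{enumerate}
\end{Thm}

Part (3) yields a smooth solution only if $f$ is strongly $r$-bunched for every $r$. In that case all center Lyapunov exponents of all invariant measures are zero. Condition \eqref{CB}, on the other hand, is $C^1$-open. By the density of stable accessibility \cite{DW}, Theorem \ref{Main} applies to a $C^1$-open and dense subset of the smooth center bunched diffeomorphisms. Together with parts (1) and (2) it gives the following.

\begin{Cor}\label{MainCor}
Let $f$ be as in Theorem \ref{Main}.
\begin{enumerate}
\item A function $\varphi\in C^\infty(M)$ has the form $\Phi\circ f-\Phi+c$ with $\Phi\in C^\infty(M)$ and $c\in\R$ if and only if all periodic cycle functionals vanish on $\varphi$.
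\item The operator $\Phi\mapsto\Phi\circ f-\Phi$ is an isomorphism of $C^\infty(M)/\R$ onto a closed subspace of $C^\infty(M)$.
\item If $f$ preserves a smooth volume and $\varphi$ is smooth, then every measurable solution of \eqref{CE} agrees almost everywhere with a smooth solution.
\item If an $f$-invariant measure has a continuous positive density, then this density is smooth.
\end{enumerate}
\end{Cor}

\subsection{Outline of the paper}
The proof of Theorem \ref{WThm}(3) compares $\Phi$ at different points by means of $C^r$ holonomies, which is where the higher bunching enters. We transport instead a single oscillating average of $\Phi$ over a small center disc. It differs negligibly from the corresponding averages over the iterates of the disc. Each transport loses a fixed proportion of the exponent in our estimates, but the exponent can be made as large as we wish at the start.

Section \ref{sec:PH} collects the facts about the invariant foliations that we need. In Section \ref{sec:Discs} we show that the vanishing of such an average to high order propagates along stable and unstable leaves. We also show that this vanishing amounts to finitely many linear conditions, whose number does not depend on the size of the disc. In the manner of the auxiliary functions of transcendence theory, we can therefore combine sufficiently many frequency bands into one average which is negligible all over $M$.

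In Section \ref{sec:Scales} we deduce that the Littlewood--Paley decomposition of $\Phi$ has gaps. The part of $\Phi$ above a gap is almost invariant under $f$, hence almost constant by accessibility, and Theorem \ref{Main} follows. Corollary \ref{MainCor} is proved in Section \ref{sec:App}. The appendix contains the construction of orbits used in Section \ref{sec:Discs}.

\section{Partially hyperbolic structures}\label{sec:PH}

Until the end of Section \ref{sec:Scales}, $f$, $\varphi$ and $\Phi$ are as in Theorem \ref{Main}. We put $d=\dim M$ and $p=\dim E^c$. The hypotheses are preserved when $(f,\varphi)$ is replaced by $(f^{-1},-\varphi\circ f^{-1})$, so it suffices to prove statements about leaves in the stable case.

Since all inequalities are strict, we may assume that $\nu,\hat\nu,\gamma,\hat\gamma$ are smooth. We fix $\theta\in(0,1)$ with
\begin{equation}\label{theta}
\nu<\theta\gamma,\qquad \hat\nu<\theta\hat\gamma,\qquad \max\{\nu,\hat\nu\}<\theta\gamma\hat\gamma .
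\end{equation}
For a positive function $\mu$ we write $\mu_j(x)=\mu(x)\cdots\mu(f^{j-1}x)$. The projections of the splitting are denoted by $\pi^s,\pi^c,\pi^u$. The local leaf $\W^s_\loc(x)$ is the open ball about $x$ in its leaf of a small fixed radius.

We use the following classical facts \cite{HPS}, \cite{BP}, \cite{PS}.
\begin{itemize}
\item The local leaves are smooth and depend continuously on $x$ in the $C^\infty$ topology.
\item For $y\in\W^s_\loc(x)$ we have $\operatorname{dist}(f^jx,f^jy)\leq C\nu_j(x)\operatorname{dist}(x,y)$. All derivatives of positive order of $f^j|_{\W^s_\loc(x)}$ decay exponentially, uniformly in $x$. In particular $\mu_j(y)/\mu_j(x)$ is bounded above and below when $\mu$ is smooth.
\item In a foliation box, volume disintegrates along the plaques with a continuous positive density.
\end{itemize}

\subsection{The wavefront set of a solution}
The following argument goes back to \cite{LMM}, see also \cite{RT} and \cite{GGW}.

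\begin{Lem}\label{WFLem}
The function $\Phi$ is uniformly smooth along the local stable and unstable leaves. Every covector in $\WF\Phi$ annihilates $E^s\oplus E^u$.
\end{Lem}

\begin{proof}
Since $\Phi$ is continuous, \eqref{CE} gives $\Phi(y)-\Phi(x)=\sum_{j\geq0}(\varphi(f^jx)-\varphi(f^jy))$ for $y\in\W^s_\loc(x)$. The series converges uniformly with all derivatives along the leaf.

Let $\rho(y,x)$ be the ratio of the values at $y$ and $x$ of the conditional density of volume, taken with respect to leaf volume. By continuity and uniqueness of disintegration it does not depend on the foliation box, and
\begin{equation*}
\rho(y,x)=\rho(fy,fx)\,\frac{h(y)}{h(x)},\qquad h=\frac{\Jac (f|E^s)}{\Jac f}.
\end{equation*}
As $\rho(f^jy,f^jx)\to1$, we obtain $\rho(y,x)=\prod_{j\geq0}h(f^jy)/h(f^jx)$. Hence the density is also uniformly smooth along the plaques.

Suppose that $\xi_0\in T_x^\ast M$ does not annihilate $E^s(x)$. Let $\chi$ be a cutoff function with small support near $x$, and let $\xi$ lie in a small cone about $\xi_0$. Disintegrate $\int\chi(z)\Phi(z)e^{-i\xi\cdot z}\,dz$ along the plaques. The phase is uniformly non-stationary on each plaque, so the integral is $O(|\xi|^{-N})$ for all $N$.
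\end{proof}

If $p=0$ this proves Theorem \ref{Main}, so we assume $p\geq1$. By Lemma \ref{WFLem} and compactness we can fix the following data:
\begin{itemize}
\item finitely many small charts $U_\iota$, each relatively compact in a larger chart;
\item a subordinate smooth partition of unity $\vartheta_\iota$, and functions $\chi_\iota\in C_c^\infty(U_\iota)$ equal to $1$ near $\supp\vartheta_\iota$;
\item closed cones $\Gamma_\iota\subseteq\R^d$, and smooth functions $\psi_\iota$ supported in $\Gamma_\iota$ which are homogeneous of degree $0$ for $|\xi|\geq1$.
\end{itemize}
They are chosen so that, with $\Phi_\iota=\chi_\iota\Phi$ and some $c_0>0$,
\begin{equation}\label{Cone}
(1-\psi_\iota)\widehat{\Phi}_\iota\ \text{ decays rapidly},\qquad
\bigl\|\xi|_{E^c(z)}\bigr\|\geq c_0|\xi|\quad\text{for }\xi\in\Gamma_\iota,\ z\in U_\iota .
\end{equation}
Near a point $x$ we work in a chart with $x\in\supp\vartheta_\iota$. We take the local leaves so small that $\W^s_\loc(x)$ and $\W^u_\loc(x)$ then stay at a definite distance from $\{\chi_\iota\neq1\}$.

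\subsection{Linear holonomies}
We need the linear part of the holonomy between center directions, cf.\ \cite{PSW} and \cite{ASV}. For $y\in\W^s_\loc(x)$ let $I_n\colon T_{f^nx}M\to T_{f^ny}M$ be the identification given by a chart, and set
\begin{equation*}
H^{(n)}_{xy}=\bigl(Df^n_y|E^c\bigr)^{-1}\,\pi^c\,I_n\,Df^n_x\colon\ E^c(x)\to E^c(y).
\end{equation*}

\begin{Lem}\label{Holonomy}
The limit $H_{xy}=\lim_n H^{(n)}_{xy}$ exists, is independent of the charts and depends continuously on $(x,y)$. Moreover $\|H_{xy}-H^{(n)}_{xy}\|\leq C\theta^n$. If the local leaves are small enough, then $\|H_{xy}^{\pm1}\|\leq2$.
\end{Lem}

\begin{proof}
We have
\begin{equation*}
H^{(n+1)}_{xy}-H^{(n)}_{xy}=\bigl(Df^{n+1}_y|E^c\bigr)^{-1}\pi^c\bigl(I_{n+1}Df_{f^nx}-Df_{f^ny}I_n\bigr)Df^n_x .
\end{equation*}
The middle bracket has norm at most $C\nu_n(x)\operatorname{dist}(x,y)$. By \eqref{theta} the whole expression has norm at most $C\theta^n\operatorname{dist}(x,y)$. The same bound holds for the change in $H^{(n)}_{xy}$ when $I_n$ is replaced by parallel transport along the shortest geodesic. With that choice $H^{(n)}_{xy}$ is continuous in $(x,y)$. Finally $H^{(0)}_{xy}$ is close to an isometry when $y$ is close to $x$.
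\end{proof}

For $y\in\W^u_\loc(x)$ we define $H_{xy}$ in the same way using $f^{-1}$.

\subsection{Accessible paths}
A \emph{path with $\ell$ legs} is a sequence $(x_0,\dots,x_\ell)$ in which $x_{j+1}$ lies alternately in $\W^s_\loc(x_j)$ and in $\W^u_\loc(x_j)$. Trivial legs are allowed, and are inserted when paths are reversed or concatenated. We fix the initial point $x_0$ once and for all. A path ending at $y$ is \emph{open} if every neighborhood of it, among the paths from $x_0$ with the same number of legs, contains paths ending at all points near $y$.

The next lemma is a form of the continuous accessibility of \cite{ASV} and the uniform accessibility of \cite{Wilkinson}.

\begin{Lem}\label{Paths}
There is $\ell$ such that every $y\in M$ is the endpoint of an open path from $x_0$ with $\ell$ legs.
\end{Lem}

\begin{proof}
Let $\mathcal P_m$ be the compact space of paths from $x_0$ with $2m$ legs, each of length at most half the radius of the local leaves. Let $e$ be the endpoint map. By accessibility and Baire's theorem, some $e(\mathcal P_m)$ contains a nonempty open set $U$.

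Take a countable family of closed subsets $F$ of $\mathcal P_m$ which contains a neighborhood base at every point. The boundaries of the closed sets $e(F)$ are nowhere dense, so some point of $U$ lies on none of them. Any path $P\in\mathcal P_m$ ending at that point is open.

By continuity of the foliations, an open path remains open when a leg is appended. For the same reason, the set of points that can be reached from $U$ with $2j$ legs is open. These sets increase with $j$ and cover $M$, so one of them equals $M$. Thus every $y$ can be reached from $x_0$ with a bounded number of legs. Follow $P$, then its reverse, and then such a path to $y$.
\end{proof}

\section{Center discs}\label{sec:Discs}

\subsection{Definition}
Let $\Lambda\geq2$ bound the functions $\nu^{\pm1},\hat\nu^{\pm1},\gamma^{\pm1},\hat\gamma^{\pm1}$ and the first derivatives of $f^{\pm1}$ in our charts. Define $b$ by $\theta=\Lambda^{-4b}$, so that $0<b\leq1/2$ by \eqref{theta}, and put $\eps=b/4$. Fix $C_0\geq1$ such that, for small $R>0$,
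\begin{equation}\label{Time}
0\leq n\leq 1+\frac{2\log R}{\log\theta}\quad\Longrightarrow\quad(2\Lambda)^n\leq R^{1-C_0},
\end{equation}
and set $Q=2C_0+2$.

\begin{Not}
In this section $R$ runs through a sequence tending to $0$. \emph{All points, maps and numbers may depend on $R$}, except for exponents, orders of derivatives and objects which are said to be fixed. Let $\B$ be the closed unit ball of $\R^p$.

For a smooth map $g$ on a ball, $g=O(\omega)$ means that for every $m$ there is $C_m$ with $\|g\|_{C^m}\leq C_m\omega$ for all sufficiently small $R$. The notation $o(1)$ is understood likewise, and $O(R^\infty)$ means $O(R^K)$ for all $K$. Estimates along an orbit are uniform in the time $j$.
\end{Not}

Fix a Schwartz function $\kappa_0$ on $\R^p$ all of whose moments vanish. Fix also $\varrho\in C^\infty_c(\R^p)$, supported in the interior of $\frac12\B$ and equal to $1$ near $0$. A \emph{kernel} is a function
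\begin{equation}\label{Kernel}
\kappa(v)=\varrho(v)\sum_{l=1}^Nc_l\,\eta_l^{-p}\kappa_0(v/\eta_l),\qquad |c_l|\leq1,\quad R^{2\eps}\leq\eta_l\leq R^{\eps},
\end{equation}
with $N$ fixed. For every $g=O(1)$, Taylor's formula and the decay of $\kappa_0$ give
\begin{gather}
\|\kappa\|_{C^m}=O\bigl(R^{-2\eps(p+m)}\bigr),\qquad \int g\kappa\,dv=O(R^\infty),\label{K1}\\
\|g\kappa\|_{C^m}=O\bigl(R^{\eps(J-p-m)}\bigr)\quad\text{if $g$ vanishes to order $J\geq p+m$ at $0$.}\label{K2}
\end{gather}
A \emph{disc} is a smooth map $\sigma\colon\B\to M$. Given a kernel, we set
\begin{equation*}
W(\sigma)=\int\Phi(\sigma(v))\,\kappa(v)\,dv .
\end{equation*}

\begin{Def}
A \emph{frame} is a pair $(x,A)$, where $A\colon\R^p\to E^c(x)$ is a linear isomorphism with $\|A^{\pm1}\|=O(1)$. A disc $\sigma$ \emph{fits} $(x,A)$ if
\begin{equation*}
\sigma(v)=x+RAv+O(R^{1+b}).
\end{equation*}
This condition does not depend on the chart. The kernel $\kappa$ is \emph{$K$-null} at $(x,A)$ if $W(\sigma)=O(R^K)$ for every disc $\sigma$ which fits $(x,A)$.
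\end{Def}

The cohomological equation enters through the following observation.

\begin{Lem}\label{Orbit}
Let $n$ be as in \eqref{Time}, and let $\sigma$ be a disc with $f^j\circ\sigma=f^jx+o(1)$ for $0\leq j\leq n$.
\begin{enumerate}
\item We have $W(f^n\circ\sigma)=W(\sigma)+O(R^\infty)$.
\item If $\tilde\sigma=\sigma+O(R^Q)$, then $f^j\circ\tilde\sigma=f^j\circ\sigma+O(R^{C_0+2})$ for $0\leq j\leq n$.
\end{enumerate}
The same statements hold for $f^{-1}$.
\end{Lem}

\begin{proof}
The difference in (1) is $\sum_{j<n}\int(\varphi\circ f^j\circ\sigma)\,\kappa\,dv$, and \eqref{K1} applies to each term.

For (2) fix $m$. The map $\tau\mapsto f\circ\tau$ is smooth on $C^m(\B)$, with locally bounded second derivative. Its derivative at a constant map has norm at most $\Lambda$. It is therefore $2\Lambda$-Lipschitz on a $C^m$-ball of fixed radius about any constant map. Now use induction on $j$ and \eqref{Time}.
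\end{proof}

\subsection{Extrapolation}
The iterates of a disc may be very thin and curved. The next notion records the scale at which they still look like flat center discs.

\begin{Def}
Let $R^{C_0}\leq w\leq1$. A disc $\tau=z+o(1)$ has \emph{width $w$} if there are a linear isometry $I\colon\R^p\to E^c(z)$ and a fixed $r>0$ with the following property. For each $v_0\in\frac12\B$ there is a map $G\colon r\B\to\B$ such that, uniformly in $v_0$,
\begin{equation}\label{Width}
G(0)=v_0,\qquad G=O(1),\qquad \tau(G(u))=\tau(v_0)+w\bigl(Iu+o(1)\bigr).
\end{equation}
\end{Def}

A disc which fits a frame $(x,A)$ has width $R$, as we see by taking $G(u)=v_0+A^{-1}Iu$. If $\tau$ has width $w$ and $\delta=O(wR^b)$, then $\tau+t\delta$ has width $w$, uniformly for $0\leq t\leq1$.

Let $\tau$ have width $w$ in the chart $U_\iota$, and let $h$ be smooth with support in $\supp\varrho$. We put
\begin{equation*}
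T_\beta(\tau,h)=(2\pi)^{-d}\int\widehat\Phi_\iota(\xi)\,(i\xi)^\beta\Bigl(\int e^{i\xi\cdot\tau(v)}h(v)\,dv\Bigr)d\xi .
\end{equation*}
This is the distribution $(\partial^\beta\Phi)\circ\tau$ evaluated on $h$.

\begin{Lem}\label{Fourier}
The outer integral converges absolutely, and for $|\beta|=q$ we have
\begin{equation}\label{TEst}
|T_\beta(\tau,h)|\leq C\,w^{-p-d-q}\,\|h\|_{C^{q+d+1}} .
\end{equation}
If $\delta=O(wR^b)$, then $g(t)=W(\tau+t\delta)$ is smooth on $[0,1]$. With $C_1=C_0(p+d)+p+d+1$ we have, uniformly in $t$,
\begin{equation}\label{gEst}
g^{(q)}(t)=\sum_{|\beta|=q}\frac{q!}{\beta!}\,T_\beta(\tau+t\delta,\delta^\beta\kappa)=O\bigl(R^{bq/2-C_1}\bigr).
\end{equation}
\end{Lem}

\begin{proof}
Let $P\colon\R^d\to\R^p$ be a left inverse of $I$ of bounded norm, and put $U=w^{-1}P\tau$. By \eqref{Width},
\begin{equation*}
U(G(u))=U(v_0)+u+o(1).
\end{equation*}
Hence $U$ is a local coordinate system near each $v_0\in\frac12\B$. In these coordinates the maps $v$ and $\tau/w$ have bounded derivatives of all positive orders, and $\partial\tau/\partial U=w(I+o(1))$. The Jacobian $\mathcal J=|\det\partial v/\partial U|$ is therefore bounded together with all its $U$-derivatives.

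The vector fields $\partial/\partial U_1,\dots,\partial/\partial U_p$ are defined on all of $\frac12\B$. They preserve the measure $dU=\mathcal J^{-1}dv$, whose total mass is $O(w^{-p})$. For $\xi\in\Gamma_\iota\setminus\{0\}$ the $U$-gradient of $\xi\cdot\tau/(w|\xi|)$ is bounded below, by \eqref{Cone}. Integrating by parts $m$ times in $\int e^{i\xi\cdot\tau}h\mathcal J\,dU$, we obtain
\begin{equation*}
\Bigl|\int e^{i\xi\cdot\tau}h\,dv\Bigr|\leq C_m\,w^{-p}\,(w|\xi|)^{-m}\|h\|_{C^m},\qquad \xi\in\Gamma_\iota\setminus\{0\}.
\end{equation*}
We use this with $m=q+d+1$ when $\xi\in\Gamma_\iota$ and $|\xi|\geq1/w$, and the trivial bound otherwise. Since $\widehat\Phi_\iota$ is bounded and decays rapidly outside $\Gamma_\iota$, \eqref{TEst} follows.

Mollifying $\Phi_\iota$ and using dominated convergence gives $W(\tau+t\delta)=T_0(\tau+t\delta,\kappa)$. The same bounds allow us to differentiate under the integral. Finally \eqref{K1} gives
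\begin{equation*}
\|\delta^\beta\kappa\|_{C^{q+d+1}}=O\bigl(w^qR^{bq-2\eps(p+q+d+1)}\bigr).
\end{equation*}
As $2\eps=b/2$ and $w\geq R^{C_0}$, this proves \eqref{gEst}.
\end{proof}

\begin{Lem}\label{Extrapolation}
Let $\tau$ have width $w$, and let $\delta=O(wR^b)$ and $K>0$. Suppose that $W(\tau+t\delta)=O(R^K)$ for every choice of $t=t(R)\in[0,R^Q]$. Then
\begin{equation*}
W(\tau+\delta)=O(R^{K^\ast}),\qquad K^\ast=\frac{bK}{4Q}-C_1 .
\end{equation*}
\end{Lem}

\begin{proof}
Choosing $t$ where $|g|$ is largest shows that the hypothesis holds uniformly on $[0,R^Q]$. Let $q=\lceil K/(2Q)\rceil$, and let $P$ be the Taylor polynomial of $g$ at $0$ of degree $q-1$. By \eqref{gEst},
\begin{equation*}
|g(t)-P(t)|\leq CR^{bq/2-C_1}t^q,\qquad 0\leq t\leq1 .
\end{equation*}
Hence $|P|\leq C(R^K+R^{bq/2-C_1+Qq})$ on $[0,R^Q]$. For a polynomial of degree $q-1$, passing from $[0,R^Q]$ to $[0,1]$ costs at most a factor $CR^{-Q(q-1)}$. Thus $|g(1)|\leq C(R^{K/2}+R^{bq/2-C_1})$, which is $O(R^{K^\ast})$.
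\end{proof}

\subsection{Transport along stable leaves}
We construct discs at two points of a stable leaf whose iterates come closer to each other than their width, while both are still small. Center bunching is what makes this possible. The discs are finite time analogues of the fake center leaves of \cite{BW}.

\begin{Prop}\label{TwoDiscs}
Let $(x,A)$ be a frame and $y\in\W^s_\loc(x)$. There are an integer $n$ as in \eqref{Time}, a number $w$, a disc $\sigma$ fitting $(x,A)$ and a disc $\sigma'$ fitting $(y,H_{xy}A)$, such that:
\begin{enumerate}
\item $f^j\circ\sigma=f^jx+O(R^b)$ and $f^j\circ\sigma'=f^jy+O(R^b)$ for $0\leq j\leq n$;
\item $\tau=f^n\circ\sigma$ has width $w$;
\item $f^n\circ\sigma'=\tau+O(wR^b)$.
\end{enumerate}
\end{Prop}

\begin{proof}
All cocycles are evaluated at $x$. Their values at $y$ differ by bounded factors. At time $j$ we use one chart for both $f^jx$ and $f^jy$.

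\emph{Step 1: the time $n$.} Let $n$ be the least integer with $\nu_n/\gamma_n\leq R^{1+b}$, and put
\begin{equation*}
w=R\gamma_n,\qquad R_j=R/\hat\gamma_j .
\end{equation*}
Since $\Lambda^{-2}\leq\nu/\gamma\leq\theta$, we have $\theta^{n-1}\geq R^2$ and $\Lambda^{-2n}\leq R$. Thus $n$ is as in \eqref{Time}, and
\begin{equation}\label{nEst}
\theta^n\leq R^{2b},\qquad \nu_n\leq wR^b,\qquad w\geq R^{C_0}.
\end{equation}
For $j\leq n$ we have $\nu_j/\gamma_j\geq\Lambda^{-2}R^{1+b}$. By \eqref{theta} it follows that $R_j\leq R\theta^j\gamma_j/\nu_j\leq\Lambda^2\theta^jR^{-b}$. If $\Lambda^j>R^{-1/2}$, then $\theta^j<R^{2b}$. Otherwise $R_j\leq R\Lambda^j\leq R^{1/2}$. In both cases
\begin{equation}\label{Small}
R\gamma_j\leq R_j\leq\Lambda^2R^b,\qquad 0\leq j\leq n .
\end{equation}
So all three weights in Lemma \ref{BVP} are $O(R^b)$.

\emph{Step 2: the disc $\sigma$.} We apply case (a) of Lemma \ref{BVP} along the orbit of $x$, with $\bar X_j=0$, $g^-(v)=RAv$ and $g^+=0$. This yields a disc $\sigma=x+X_0$ with $f^j\circ\sigma=f^jx+X_j$. Setting $Z_j(v)=R\,Df_x^jAv$, we have
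\begin{equation}\label{XEst}
X_j=Z_j+O(R^bR_j)=O(R_j),\qquad (\pi^s+\pi^c)X_0=RAv,\qquad \pi^uX_n=0 .
\end{equation}
In particular $\sigma$ fits $(x,A)$.

\emph{Step 3: the width.} Let $v_0\in\frac12\B$, and let $I\colon\R^p\to E^c(f^nx)$ be an isometry. We apply case (b) along the orbit of $x$ in a new variable $u\in\B$. The data are the constant maps $\bar X_j=X_j(v_0)$, together with $g^-=0$ and $g^+(u)=wIu$. We obtain $Y_j=O(R\gamma_j)$ with $Y_n=wIu+O(wR^b)$, and $Y_j(0)=0$ by uniqueness. Put
\begin{equation*}
G(u)=v_0+(RA)^{-1}\pi^cY_0(u).
\end{equation*}
Then $G=O(1)$ and $G(0)=v_0$, so $G(r\B)\subseteq\B$ for a fixed $r>0$.

The orbit $X_j(v_0)+Y_j(u)$ has $(E^s\oplus E^c)$-component $RAG(u)$ at time $0$, and $E^u$-component $0$ at time $n$. By \eqref{XEst} and uniqueness in case (a), it coincides with $X_j(G(u))$. For $j=n$ this is \eqref{Width}, and (2) is proved.

\emph{Step 4: the disc $\sigma'$.} Let $F_j$ and $F_j'$ be the maps \eqref{Fj} along the orbits of $x$ and $y$, and let $L_j$ and $L_j'$ be their derivatives at $0$. The difference $F'_j-F_j$ vanishes at $0$, and all its derivatives are $O(\nu_j)$. Therefore
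\begin{equation}\label{eEst}
e_j:=F'_j(X_j)-X_{j+1}=(L'_j-L_j)Z_j+O(R^b\nu_jR_j)=O(\nu_jR_j).
\end{equation}
By \eqref{theta} we have $\nu_jR_j\leq R\theta^j\gamma_j$. We can thus apply case (c) along the orbit of $y$, with $\bar X_j=X_j$, $g^-=-\pi^sX_0$ and $g^+=0$. From now on the projections are those along the orbit of $y$. We obtain $Y'_j=O(R\theta^j\gamma_j)$ and a disc $\sigma'$ with
\begin{equation*}
f^j\circ\sigma'=f^jy+X_j+Y'_j .
\end{equation*}
Now (1) follows from \eqref{Small}. Statement (3) follows from \eqref{nEst}, because $f^ny-f^nx=O(\nu_n)$ and $Y'_n=O(\theta^nw)$.

It remains to identify the linear part of $\sigma'$. Let $\tilde Y_j$ be given by \eqref{Linear} along the orbit of $y$, with the data $(L_j'-L_j)Z_j$, $-\pi^sZ_0$ and $0$ in place of $e_j$, $g^-$ and $g^+$. By \eqref{XEst}, \eqref{eEst}, \eqref{LinearEst} and Lemma \ref{BVP}, we have $Y'_0=\tilde Y_0+O(R^{1+b})$. Hence $\sigma'=y+Z'_0+O(R^{1+b})$, where $Z'_j=Z_j+\tilde Y_j$. By construction,
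\begin{equation*}
Z'_{j+1}=L'_jZ'_j,\qquad \pi^sZ'_0=0,\qquad (\pi^c+\pi^u)Z'_n=(\pi^c+\pi^u)Z_n .
\end{equation*}
Consequently $\pi^cZ'_0=RH^{(n)}_{xy}Av$ and $\pi^uZ'_0=O(\hat\nu_nR_n)=O(R\theta^n)$. Lemma \ref{Holonomy} and \eqref{nEst} now show that $\sigma'$ fits $(y,H_{xy}A)$.
\end{proof}

\subsection{Null kernels}

\begin{Prop}\label{Propagation}
For every $K'$ there is $K$ with the following property. If a kernel is $K$-null at a frame $(x,A)$, and $y$ lies in $\W^s_\loc(x)$ or $\W^u_\loc(x)$, then it is $K'$-null at $(y,H_{xy}A)$.
\end{Prop}

\begin{proof}
Let $n,w,\sigma,\sigma',\tau$ be as in Proposition \ref{TwoDiscs}, and let $\tilde\sigma$ be any disc fitting $(y,H_{xy}A)$. Choose any $s=s(R)\in[0,R^Q]$ and put $\sigma'_s=\sigma'+s(\tilde\sigma-\sigma')$. By Lemma \ref{Orbit}(2) and $w\geq R^{C_0}$,
\begin{equation*}
\delta:=f^n\circ\sigma'_s-\tau=O(wR^b).
\end{equation*}
For any $t=t(R)\in[0,R^Q]$, Lemma \ref{Orbit}(2) for $f^{-1}$ shows that
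\begin{equation*}
f^{-n}\circ(\tau+t\delta)=\sigma+O(R^{C_0+2}),
\end{equation*}
and that the intermediate iterates are equally close to those of $\sigma$. This disc fits $(x,A)$. The hypothesis and Lemma \ref{Orbit}(1) therefore give $W(\tau+t\delta)=O(R^K)$. By Lemmas \ref{Extrapolation} and \ref{Orbit}(1),
\begin{equation*}
W(\sigma'_s)=W(\tau+\delta)+O(R^\infty)=O(R^{K^\ast}).
\end{equation*}
The choice of $s$ was arbitrary, $\sigma'$ has width $R$, and $\tilde\sigma-\sigma'=O(R^{1+b})$. If $K^\ast>0$, a second application of Lemma \ref{Extrapolation} gives $W(\tilde\sigma)=O(R^{K^{\ast\ast}})$. It remains to take $K$ so large that $K^\ast>0$ and $K^{\ast\ast}\geq K'$.
\end{proof}

\begin{Prop}\label{Existence}
For every $K$ there is $N$ with the following property. Given a frame $(x,A)$ and $\eta_1,\dots,\eta_N\in[R^{2\eps},R^\eps]$, there are $c_1,\dots,c_N$ with $\max|c_l|=1$ such that the kernel \eqref{Kernel} is $K$-null at $(x,A)$.
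\end{Prop}

\begin{proof}
Put $\sigma_0(v)=x+RAv$. Choose $q\geq1$ with $bq/2-C_1\geq K$. Then choose $J\geq p+q+d$ with
\begin{equation*}
\eps(J-p-q-d)\geq K+p+d+q .
\end{equation*}
Consider the homogeneous linear equations
\begin{equation}\label{Conditions}
T_\beta(\sigma_0,v^{\beta'}\kappa)=0,\qquad |\beta|<q,\quad|\beta'|<J,
\end{equation}
in the unknowns $c_l$. Their number depends only on $K$. If $N$ exceeds this number, then for each $R$ there is a solution with $\max|c_l|=1$.

Let $\sigma=\sigma_0+\delta$ fit $(x,A)$. By \eqref{gEst} and Taylor's formula,
\begin{equation*}
W(\sigma)=\sum_{|\beta|<q}\frac1{\beta!}\,T_\beta(\sigma_0,\delta^\beta\kappa)+O(R^K).
\end{equation*}
By \eqref{Conditions} we may subtract from $\delta^\beta$ its Taylor polynomial of degree $J-1$ at $v=0$. Each term is then $O(R^K)$, by \eqref{K2} and by \eqref{TEst} with $w=R$.
\end{proof}

\section{Dyadic scales}\label{sec:Scales}

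\subsection{Definition}
Let $1=\sum_{k\geq0}\Delta_k$ be a standard Littlewood--Paley decomposition of $\R^d$. For $k\geq1$ the symbol of $\Delta_k$ is supported in $\{2^{k-1}\leq|\xi|\leq2^{k+1}\}$. We consider the bounded sequence
\begin{equation*}
a_k=\max_\iota\|\Delta_k\Phi_\iota\|_{L^\infty}.
\end{equation*}
To prove Theorem \ref{Main} we have to show that $a_k=O(2^{-\alpha k})$ for every $\alpha$.

Let $T$ be one of the finitely many operators
\begin{equation*}
g\mapsto\chi_{\iota'}\vartheta_\iota\, g,\qquad g\mapsto\chi_{\iota'}\cdot\bigl((\vartheta_\iota\, g)\circ f\bigr),
\end{equation*}
read from the chart $U_\iota$ to the chart $U_{\iota'}$. Each is a change of variables followed by a cutoff. By the usual non-stationary phase argument there is $L_0$ such that, for all $m$,
\begin{equation}\label{Orthogonality}
\|\Delta_jT\Delta_k\|_{L^\infty\to L^\infty}\leq C_m2^{-m\max\{j,k\}}\qquad\text{if }|j-k|>L_0 .
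\end{equation}
Since $\Phi=\sum_\iota\vartheta_\iota\Phi_\iota$, it follows that
\begin{equation}\label{Inner}
a_k\leq C\max_\iota\max_{|j-k|\leq L_0}\ \sup_{\supp\vartheta_\iota}|\Delta_j\Phi_\iota|+C_m2^{-mk}.
\end{equation}

We now specify $\kappa_0$. Let $\ell$ be as in Lemma \ref{Paths}. Consider all isomorphisms $B\colon\R^p\to E^c(z)$ with $z\in U_\iota$ and $\|B^{\pm1}\|\leq2^\ell$. By \eqref{Cone}, $|B^\ast\xi|$ is uniformly comparable to $|\xi|$ on $\Gamma_\iota$. Hence we can fix a function $\mathfrak m\in C_c^\infty(\R^p\setminus\{0\})$, equal to $1$ on a large annulus, and then an integer $L\geq2L_0+1$, with the following property. For large $k$, for all such $B$, and for all $\xi\in\Gamma_\iota$ in the support of the symbol of $\Delta_j$,
\begin{equation}\label{Flat}
\mathfrak m(2^{-k}B^\ast\xi)=
\begin{cases}1&\text{if }|j-k|\leq L_0,\\ 0&\text{if }|j-k|>L-L_0.\end{cases}
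\end{equation}
Define $\kappa_0$ by $\int\kappa_0(v)e^{i\zeta\cdot v}dv=\mathfrak m(\zeta)$. In the chart $U_\iota$ put
\begin{equation*}
V_{k,B}(y)=\int\Phi_\iota(y+2^{-k}Bv)\,\kappa_0(v)\,dv=\bigl(\mathfrak m(2^{-k}B^\ast D)\Phi_\iota\bigr)(y),\qquad y\in\R^d .
\end{equation*}

\begin{Lem}\label{Multiplier}
Let $B,B'$ be as above. Up to errors which are $O(2^{-mk})$ in $L^\infty$ for every $m$, we have:
\begin{enumerate}
\item $\Delta_jV_{k,B}=\Delta_j\Phi_\iota$ if $|j-k|\leq L_0$, and $\Delta_jV_{k,B}=0$ if $|j-k|>L-L_0$;
\item $\|V_{k,B}-V_{k,B'}\|_{L^\infty}\leq C\|B-B'\|\max_{|j-k|\leq L}a_j$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{Cone} we may replace $\Phi_\iota$ by $\psi_\iota(D)\Phi_\iota$ at the cost of an admissible error. Then (1) follows from \eqref{Flat}. The multiplier
\begin{equation*}
\bigl(\mathfrak m(2^{-k}B^\ast\xi)-\mathfrak m(2^{-k}B'^\ast\xi)\bigr)\psi_\iota(\xi)
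\end{equation*}
is a dilate of a function with support in a fixed annulus and with all derivatives $O(\|B-B'\|)$. Its convolution kernel therefore has $L^1$ norm $O(\|B-B'\|)$. By \eqref{Flat} it annihilates $\Delta_j\Phi_\iota$ for $|j-k|>L$. This proves (2).
\end{proof}

\subsection{Peaks}
For a positive integer $t$ let $J_t=[(1+\eps)t,(1+2\eps)t]$. Given $\alpha>0$ and $D>1$, we call an integer $k\in J_t$ a \emph{peak} if
\begin{equation*}
a_k\geq2^{-\alpha t}\qquad\text{and}\qquad a_j\leq Da_k\quad\text{for }|j-k|\leq L .
\end{equation*}

\begin{Prop}\label{FewPeaks}
For every $\alpha>0$ there is $N$ with the following property. For every $D>1$ and all sufficiently large $t$, the interval $J_t$ does not contain $N$ peaks at mutual distances greater than $L$.
\end{Prop}

\begin{proof}
Applying Proposition \ref{Propagation} $\ell$ times, we find $K$ such that a $K$-null kernel is still $(\alpha+1)$-null after transport along $\ell$ legs. Let $N$ correspond to $K$ in Proposition \ref{Existence}. It does not depend on $D$.

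Suppose that for some $D$, and for a sequence $t\to\infty$, there are peaks $k_1,\dots,k_N\in J_t$ at mutual distances greater than $L$. Put $R=2^{-t}$ and $\eta_l=2^{-k_l}/R$, so that $\eta_l\in[R^{2\eps},R^\eps]$. Fix an isometry $A_0\colon\R^p\to E^c(x_0)$. By Proposition \ref{Existence} we can choose $c_l$, with $\max|c_l|=1$, such that $\kappa$ is $K$-null at $(x_0,A_0)$. Let
\begin{equation*}
S=\max_l|c_l|\,a_{k_l}\geq R^\alpha ,
\end{equation*}
and number the peaks so that the maximum is attained for $l=1$. By \eqref{Inner} there are $\iota$, an index $j$ with $|j-k_1|\leq L_0$ and a point $y_\ast\in\supp\vartheta_\iota$ such that
\begin{equation}\label{Lower}
|c_1\,\Delta_j\Phi_\iota(y_\ast)|\geq S/C .
\end{equation}
After passing to a subsequence, $\iota$ is fixed and $y_\ast$ converges to a point $y_\infty$. Take an open path from $x_0$ to $y_\infty$ with $\ell$ legs. Let $B_\infty$ be the image of $A_0$ under the linear holonomies along it.

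Let $y=y(R)$ be any sequence tending to $y_\infty$. Since the path is open, for small $R$ there are paths from $x_0$ to $y$ which converge to it. Transporting $A_0$ along them gives frames $(y,B)$ with $\|B^{\pm1}\|\leq2^\ell$, and $B\to B_\infty$ by Lemma \ref{Holonomy}. The kernel $\kappa$ is $(\alpha+1)$-null at $(y,B)$. We apply this to the disc $v\mapsto y+RBv$. Removing the cutoff $\varrho$ changes the integral by $O(R^\infty)$, so
\begin{equation*}
\sum_lc_lV_{k_l,B}(y)=O(R^{\alpha+1}).
\end{equation*}
Each $k_l$ is a peak. By Lemma \ref{Multiplier}(2), replacing $B$ by $B_\infty$ therefore changes the sum by at most $CND\|B-B_\infty\|S+O(R^\infty)$. Hence the bounded function
\begin{equation*}
V=\sum_lc_lV_{k_l,B_\infty}
\end{equation*}
satisfies $|V(y)|/S\to0$. As the sequence $y$ was arbitrary, this convergence is uniform on the ball $|y-y_\ast|\leq R$.

The convolution kernel of $\Delta_j$ lives at the scale $2^{-j}=O(R^{1+\eps})$. Its mass outside the ball of radius $R$ is thus $O(R^\infty)$, and we conclude that $|\Delta_jV(y_\ast)|/S\to0$. On the other hand $|j-k_l|>L-L_0$ for $l\neq1$, so Lemma \ref{Multiplier}(1) gives
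\begin{equation*}
\Delta_jV(y_\ast)=c_1\Delta_j\Phi_\iota(y_\ast)+O(R^\infty).
\end{equation*}
This contradicts \eqref{Lower}.
\end{proof}

\subsection{Gaps}

\begin{Prop}\label{Gap}
For every $\alpha>0$ there is $C$ with the following property. If $k\geq1$ and $a_j\leq2^{-\alpha k}$ for $|j-k|\leq L$, then
\begin{equation*}
a_j\leq Ck^2\,2^{-\alpha k}\qquad\text{for all }j>k+L_0 .
\end{equation*}
\end{Prop}

\begin{proof}
Write $\Phi=\Phi^\flat+\Phi^\sharp$, where
\begin{equation*}
\Phi^\flat=\sum_\iota\vartheta_\iota\sum_{j\leq k}\Delta_j\Phi_\iota,\qquad
\Phi^\sharp=\sum_\iota\vartheta_\iota\sum_{j>k}\Delta_j\Phi_\iota .
\end{equation*}
The last series converges uniformly, and $\Phi^\flat$ has Lipschitz constant $O(2^k)$. By \eqref{CE},
\begin{equation*}
g:=\Phi^\sharp\circ f-\Phi^\sharp=\varphi-(\Phi^\flat\circ f-\Phi^\flat).
\end{equation*}
We estimate $\Delta_i(\chi_{\iota'}g)$ by means of \eqref{Orthogonality}. For $i\leq k+L_0$ we use the first expression for $g$. The terms with $k<j\leq k+2L_0$ are $O(2^{-\alpha k})$ by hypothesis, and the others are $O(2^{-mj})$ for every $m$. For $i>k+L_0$ the second expression gives the bound $O(2^{-mi})$. Summing over $i$, we find
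\begin{equation*}
\|g\|_{L^\infty}\leq Ck\,2^{-\alpha k}.
\end{equation*}

Let $y\in\W^s_\loc(x)$. By Lemma \ref{WFLem}, $\Phi^\sharp$ has Lipschitz constant $O(2^k)$ along the local leaves. For every $n$ we therefore have
\begin{equation*}
|\Phi^\sharp(x)-\Phi^\sharp(y)|\leq2n\|g\|_{L^\infty}+C2^k(\max\nu)^n .
\end{equation*}
If $n$ is a large fixed multiple of $k$, the right-hand side is $O(k^22^{-\alpha k})$. The same holds along unstable leaves. By Lemma \ref{Paths}, $\Phi^\sharp$ differs from a bounded constant by $O(k^22^{-\alpha k})$ on all of $M$. For $j>k+L_0$, this constant and $\Phi^\flat$ contribute only $O(2^{-mj})$ to $a_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\alpha>0$, and let $N$ be as in Proposition \ref{FewPeaks}. Choose $D$ so large that
\begin{equation}\label{DChoice}
D^{\eps/(8NL)}\geq2^{\alpha+1}.
\end{equation}
Let $t$ be large. A maximal set of peaks in $J_t$ at mutual distances greater than $L$ has fewer than $N$ elements, and every peak is within distance $L$ of it. Hence $J_t$ contains an interval of length $\eps t/(2N)$ without peaks. Let $k$ be an integer nearest to its midpoint.

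We claim that $a_j<2^{-\alpha t}$ for $|j-k|\leq L$. Suppose that this fails for some $j$. Since $j$ is not a peak, there is $j'$ with $|j'-j|\leq L$ and $a_{j'}>Da_j$. We can repeat this step at least $\eps t/(8NL)$ times without leaving the interval. By \eqref{DChoice} we reach an index $j''$ with $a_{j''}\geq2^t$. This is impossible for large $t$, because the sequence $(a_j)$ is bounded.

Since $t\leq k\leq5t/4$, the claim allows us to apply Proposition \ref{Gap} with the exponent $\alpha/2$. We obtain
\begin{equation*}
\max\{a_{2t},a_{2t+1}\}\leq Ct^2\,2^{-\alpha t/2}
\end{equation*}
for all large $t$. Thus $a_j=O(2^{-\alpha j/5})$. As $\alpha$ was arbitrary, every $\Phi_\iota$ is smooth, and so is $\Phi$.
\end{proof}

\section{Consequences}\label{sec:App}

\begin{proof}[Proof of Corollary \ref{MainCor}]
Statement (1) follows from Theorem \ref{WThm}(1) and from Theorem \ref{Main} applied to $\varphi-c$. Statement (3) follows from Theorem \ref{WThm}(2) and Theorem \ref{Main}.

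For (2) fix an invariant probability measure $\lambda$. The constant in (1) equals $\int\varphi\,d\lambda$. Hence the range of the operator is the common kernel of $\lambda$ and of the periodic cycle functionals. These are all continuous in the $C^1$ norm, so the range is closed. A continuous invariant function is constant along stable and unstable leaves, and therefore constant. The open mapping theorem now gives (2).

If $\rho$ is a continuous positive invariant density, then $\log\rho\circ f-\log\rho=-\log\Jac f$. So (4) follows from Theorem \ref{Main}.
\end{proof}

\begin{Rem}
In the proof of Theorem \ref{Main}, center bunching is used only in Lemma \ref{Holonomy} and Proposition \ref{TwoDiscs}. We do not know whether the theorem holds without it. By Corollary \ref{MainCor}(2), for every $r$ there are $r'$ and $C$ such that
\begin{equation*}
\|\Phi-\Phi(x_0)\|_{C^r}\leq C\,\|\Phi\circ f-\Phi\|_{C^{r'}},\qquad\Phi\in C^\infty(M).
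\end{equation*}
We make no claim about the optimal $r'$. For data of finite smoothness, \cite[Theorem A]{Wilkinson} gives precise information under its stronger hypothesis.
\end{Rem}

\appendix
\section{Orbits with prescribed boundary values}

This appendix contains the finite time version of the Lyapunov--Perron construction used in Proposition \ref{TwoDiscs}. We keep the conventions of Section \ref{sec:Discs}. Given a point $z$ and charts along its orbit, put
\begin{equation}\label{Fj}
F_j(X)=f(f^jz+X)-f^{j+1}z,\qquad L_j=DF_j(0).
\end{equation}
Let $(E^-,E^+,\mu)$ be one of the triples
\begin{equation*}
\text{(a)}\ \ (E^s\oplus E^c,\,E^u,\,\hat\gamma^{-1}),\qquad
\text{(b)}\ \ (E^s,\,E^c\oplus E^u,\,\gamma),\qquad
\text{(c)}\ \ (E^s,\,E^c\oplus E^u,\,\theta\gamma).
\end{equation*}
Let $\pi^\pm$ be the corresponding projections along the orbit of $z$, and put $\omega_j=R\mu_j(z)$. The linear problem
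\begin{equation*}
Y_{j+1}=L_jY_j+e_j,\qquad \pi^-Y_0=g^-,\qquad \pi^+Y_n=g^+
\end{equation*}
has the unique solution
\begin{equation}\label{Linear}
Y_j^{\mathrm{lin}}=Df^jg^-+Df^{j-n}g^++\sum_{i=0}^{j-1}Df^{j-1-i}\pi^-e_i-\sum_{i=j}^{n-1}Df^{j-1-i}\pi^+e_i .
\end{equation}
In each case $\mu$ lies strictly between the rates of $Df$ on the summands of $E^-$ and those on the summands of $E^+$. The sums are therefore dominated by geometric series. In every $C^m$ norm we obtain
\begin{equation}\label{LinearEst}
\max_j\frac{\|Y^{\mathrm{lin}}_j\|}{\omega_j}\leq C\Bigl(\frac{\|g^-\|}{\omega_0}+\frac{\|g^+\|}{\omega_n}+\max_j\frac{\|e_j\|}{\omega_j}\Bigr),
\end{equation}
with $C$ independent of $z$ and $n$.

\begin{Lem}\label{BVP}
Suppose that $\omega_j=O(R^b)$ for $0\leq j\leq n$. Let $\bar X_j\colon\B\to\R^d$, $g^-\colon\B\to E^-(z)$ and $g^+\colon\B\to E^+(f^nz)$ be smooth maps with
\begin{equation*}
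\bar X_j=O(R^b),\qquad e_j:=F_j(\bar X_j)-\bar X_{j+1}=O(\omega_j),\qquad g^-=O(\omega_0),\qquad g^+=O(\omega_n).
\end{equation*}
For small $R$ there are then smooth maps $Y_j=Y^{\mathrm{lin}}_j+O(R^b\omega_j)=O(\omega_j)$ such that
\begin{equation*}
\bar X_{j+1}+Y_{j+1}=F_j(\bar X_j+Y_j),\qquad \pi^-Y_0=g^-,\qquad \pi^+Y_n=g^+ .
\end{equation*}
The constants depend only on $f$, the charts and the constants in the hypotheses. Moreover, for small $R$, a sequence of vectors $X_j=O(R^b)$ with $X_{j+1}=F_j(X_j)$ is determined by $\pi^-X_0$ and $\pi^+X_n$.
\end{Lem}

\begin{proof}
The equation to be solved is
\begin{equation*}
Y_{j+1}=L_jY_j+e_j+\mathcal N_j(Y_j),\qquad \mathcal N_j(Y)=F_j(\bar X_j+Y)-F_j(\bar X_j)-L_jY .
\end{equation*}
Fix $m$. We have $\mathcal N_j(0)=0$ and
\begin{equation*}
\mathcal N_j(Y)-\mathcal N_j(Y')=\int_0^1\bigl[DF_j\bigl(\bar X_j+sY+(1-s)Y'\bigr)-DF_j(0)\bigr]ds\;(Y-Y').
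\end{equation*}
Since $C^m(\B)$ is a Banach algebra, $\mathcal N_j$ has Lipschitz constant $O(R^b)$ on any ball of radius $O(R^b)$ about $0$ in $C^m(\B)$.

Replace $e_i$ by $e_i+\mathcal N_i(Y_i)$ in \eqref{Linear}. By \eqref{LinearEst}, for small $R$ the resulting map preserves a ball of fixed radius in the norm $\max_j\omega_j^{-1}\|Y_j\|_{C^m}$, and contracts it by a factor $O(R^b)$. Its fixed point satisfies the stated estimates. The fixed points for different $m$ agree, and they are smooth in the variable in $\B$ by the implicit function theorem.

For the last assertion, take one of two such sequences as $\bar X_j$. Their difference solves the same equation with $e_j=0$ and $g^\pm=0$. Its weighted norm is thus at most $O(R^b)$ times itself, so it vanishes.
\end{proof}

\end{document}
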